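\documentclass[12pt]{amsart}
\usepackage{amsfonts,amsmath,amssymb,amsthm}

\newcommand{\Zz}{\mathbb{Z}}
\newcommand{\Qq}{\mathbb{Q}}
\newcommand{\Gm}{\mathbb{G}_{\mathrm m}}
\newcommand{\Gabs}{\mathrm{G}}
\newcommand{\sep}{\mathrm{sep}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\cor}{cor}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{deflemma}[theorem]{Deformation lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Metacyclic groups and specializations]{The Beckmann--Black problem for metacyclic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
The Beckmann--Black conjecture predicts that a Galois extension of a field $k$ can always be obtained by specializing a regular Galois extension of $k(T)$ with the same group. We prove it for all metacyclic groups over all number fields. The proof rests on a \emph{deformation lemma}, which adds a generator to the geometric monodromy group and leaves one fiber unchanged, provided that a certain commutator cocycle comes from Kummer theory. Over arbitrary fields of characteristic prime to the group order, the lemma also gives the conjecture for split metacyclic groups, for groups of order $\ell^4$ and for further families of metabelian groups.
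\end{abstract}

\maketitle

\section{Presentation}

\subsection{The problem}
Let $k$ be a field and $G$ a finite group. The usual way to produce Galois extensions of $k$ of group $G$ is to specialize a Galois extension of $k(T)$ of group $G$ that is regular over $k$. Beckmann \cite{Bec} asked, for $k=\Qq$, whether all Galois extensions of group $G$ are obtained in this way, and Black \cite{Bla98} conjectured that they are. We consider the following form of the question, in which the prescribed fiber need not be a field.

\medskip
\noindent
$\mathrm{BB}(G,k)$: \emph{for every continuous homomorphism $\varphi$ from the absolute Galois group of $k$ to $G$, there is a regular Galois extension of $k(T)$ of group $G$ that is unramified at $T=0$ and specializes there to $\varphi$.}
\medskip

This holds for every $G$ if $k$ is PAC \cite{Deb} and, more generally, if $k$ is ample \cite{CT}, \cite{MB}. Over $\Qq$, Beckmann's question has been answered for few groups. They include the abelian and the symmetric groups \cite{Bec}, the alternating groups and $\mathrm{PSL}_2(\mathbb F_7)$ \cite{Mes90}, \cite{Mes04}, the groups with a generic extension \cite{Bla99a}, and certain semidirect and wreath products \cite{Bla99b}, \cite{Bla01}. See \cite{Leg} for a recent discussion.

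A group is \emph{metacyclic} if it has a cyclic normal subgroup with cyclic quotient. Our main result settles the question for these groups.

\begin{theorem}\label{thm:main}
Statement $\mathrm{BB}(G,k)$ holds for every finite metacyclic group $G$ and every number field $k$. It also holds if $k$ is a global field of positive characteristic prime to $|G|$.
\end{theorem}

The closest earlier results are due to Black. She treated the dihedral groups of order $2n$ with $n$ odd \cite{Bla98}, those of order $8$ and $16$, and larger dihedral $2$-groups under assumptions on $k$ \cite{Bla99a}. Her theorem on semidirect products \cite{Bla99b} covers the groups $\Zz/m\rtimes \Zz/n$ with $m$ and $n$ coprime. In theorem \ref{thm:main} the orders of the two cyclic groups are arbitrary and the extension need not split. Generic extensions cannot give such a statement: over $\Qq$ there is none for $\Zz/8$ \cite{Sal}, nor for the quaternion group of order $16$ \cite{GMS}.

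\subsection{The deformation lemma}
We view $\varphi$ as a constant representation of the absolute Galois group of $k(T)$ and enlarge its geometric monodromy group step by step, keeping the fiber at $T=0$ fixed. It is classical that an abelian normal subgroup $A\subset G$ can be added, by twisting with a cocycle. The difficulty is to add an element $y$ that is only central modulo $A$. One can multiply the representation by $y^\chi$, with $\chi$ a character, but the product is a homomorphism modulo $A$ only, and it has to be lifted to $G$.

The deformation lemma (lemma \ref{lem:def}) gives an explicit lift. Its hypothesis bears on the cocycle formed by the commutators of $y$ with the representation: its class should be \emph{toric}, that is, a sum of corestrictions of Kummer classes. The character $\chi$ is then chosen so that the field elements defining these Kummer classes become norms from the cyclic extension cut out by $\chi$. This choice is in the spirit of the Scholz--Reichardt method \cite[chapter 2]{Ser}, where new ramification is introduced at primes that split in a large auxiliary field.

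\subsection{Applications}
They come from situations in which the commutator class can be shown to be toric.

\subsubsection{} \emph{Over an arbitrary field}, we use the flasque resolutions of Colliot-Th\'el\`ene and Sansuc \cite{CTS77}, \cite{CTS87}. These were applied to the parametrization of Galois extensions by Krashen and Neftin \cite{KN}. The outcome is theorem \ref{thm:anyfield}. If the characteristic of $k$ does not divide $|G|$, it gives $\mathrm{BB}(G,k)$ for all split metacyclic groups, for all groups whose commutator subgroup is cyclic of order not divisible by $8$, and for all groups of order $\ell^4$ with $\ell$ prime.

\subsubsection{} \emph{Over a global field}, what remains of theorem \ref{thm:main} is the $2$-part of the non-split groups. The cyclic Galois modules that occur there are of the kind responsible for the special case of the Grunwald--Wang theorem. We show, by the reciprocity law for the Brauer group, that a class is toric as soon as it comes from a proper submodule (lemma \ref{lem:global}). The commutator class of a metacyclic group always does.

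The general conjecture is not reached here. Our method leaves it open for metabelian groups over $\Qq$, and for some non-split metacyclic groups over fields that are not global.

\section{Basics}\label{sec:basics}

The absolute Galois group of a field $K$ is denoted by $\Gabs_K$ and its separable closure by $K^\sep$. Homomorphisms and cocycles are continuous. From now on, $k$ is a field and $G$ is a finite group of order prime to the characteristic of $k$. All finite Galois modules are also of order prime to the characteristic. If $B$ is such a module, $B_\ell$ is its $\ell$-primary part and $B^\vee=\Hom(B,(K^\sep)^\times)$ is its Cartier dual. We set
$$F=k(T),\qquad F_0=k((T)),$$
and fix an embedding of $F^\sep$ in $F_0^\sep$, which makes $\Gabs_{F_0}$ a subgroup of $\Gabs_F$.

\subsection{Deformations}\label{ssec:deformations}
A \emph{deformation} of a homomorphism $\varphi:\Gabs_k\to G$ is a homomorphism $\Phi:\Gabs_F\to G$ whose restriction to $\Gabs_{F_0}$ is conjugate in $G$ to the composite of $\Gabs_{F_0}\to\Gabs_k$ and $\varphi$. The composite of $\Gabs_F\to \Gabs_k$ and $\varphi$ is the \emph{constant deformation}. The \emph{geometric group} of $\Phi$ is $\Phi(\Gabs_{k^\sep(T)})$.

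The fixed field of the kernel of a deformation is unramified at $T=0$ and its specialization there is given by $\varphi$. It is a regular extension of group $G$ exactly when the geometric group is $G$. So $\mathrm{BB}(G,k)$ says that every $\varphi$ has a deformation of geometric group $G$.

Let $A$ be an abelian normal subgroup of $G$. We write $A_\Phi$ for $A$ with the action of $\Gabs_F$ by conjugation through $\Phi$. If $u:\Gabs_F\to A_\Phi$ is a cocycle, the twisted map $g\mapsto u(g)\Phi(g)$ is a homomorphism. If moreover $u$ is a coboundary on $\Gabs_{F_0}$, the twisted map is conjugate to $\Phi$ on $\Gabs_{F_0}$.

\subsection{Cocycles with large geometric image}
The next lemma is a cohomological form of the usual construction for split embedding problems with abelian kernel.

\begin{lemma}\label{lem:supply}
Let $B$ be a finite $\Gabs_F$-module and $N/F$ a finite Galois extension such that $\Gabs_N$ acts trivially on $B$. There is a class in $H^1(F,B)$ such that

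\noindent
{\rm (i)} it is a corestriction from $N$,

\noindent
{\rm (ii)} its restriction to $\Gabs_{F_0}$ is trivial,

\noindent
{\rm (iii)} its restriction to $\Gabs_{Nk^\sep}$, which is a homomorphism to $B$, is onto.
\end{lemma}

\begin{proof}
Let $m$ be the exponent of $B$. The statement for a larger field implies it for $N$, so we may assume that $\mu_m\subset N$.

Infinitely many primes of $k[T]$ are totally split in $N$. Indeed let $f\in k[T][Y]$ be the minimal polynomial of a nonzero integral primitive element of $N/F$. As $N/F$ is Galois, a prime that divides some value $f(a)$, $a\in k[T]$, and not the discriminant of $f$, is totally split. If $\Pi$ is a product of finitely many primes and $d$ is large, then $f(f(0)\Pi T^d)/f(0)$ is a non-constant polynomial prime to $\Pi$. So the values of $f$ have infinitely many prime divisors.

Let $b_1,\dots,b_r$ generate $B$. Choose distinct primes $p_1,\dots,p_r$, different from $(T)$ and totally split in $N$, and a place $q_i$ of $N$ above each $p_i$. By weak approximation there is $z_i\in N^\times$ with valuation $1$ at $q_i$, with valuation $0$ at all other places above $p_1,\dots,p_r$, and congruent to $1$ at all places above $(T)$. Let $\kappa_i:\Gabs_N\to\mu_m\simeq\Zz/m$ be the Kummer character of $z_i$. We take the class
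$$\cor_{N/F}(\kappa_1b_1+\dots+\kappa_rb_r).$$
It satisfies (i). Each $z_i$ is an $m$-th power in the completions of $N$ above $(T)$, which gives (ii). The restriction of the class to $\Gabs_N$ is the sum of the conjugates $\sigma(\kappa_jb_j)$ for $\sigma\in\Gal(N/F)$ and $1\le j\le r$. On an inertia group at $q_i$ they all vanish, except for $\kappa_ib_i$, which maps this group onto $\langle b_i\rangle$. Inertia groups lie in $\Gabs_{Nk^\sep}$, whence (iii).
\end{proof}

\subsection{Toric classes}\label{ssec:toric}
Let $K$ be a field, $E$ a finite \'etale $K$-algebra and $m$ an integer prime to the characteristic. With $R_{E/K}$ the Weil restriction, Kummer theory and Shapiro's lemma give
$$H^1(K,R_{E/K}\mu_m)=E^\times/(E^\times)^m.$$
Given a finite $\Gabs_K$-module $B$, we call a class in $H^1(K,B)$ \emph{toric} if, for some $E$ and $m$, it is the image of an element $c\in E^\times$ by a morphism of $\Gabs_K$-modules $\lambda:R_{E/K}\mu_m\to B$.

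One may replace $m$ by a multiple and take products of algebras, so toric classes form a subgroup. They are preserved by morphisms of modules and by extension of the base field. They are also preserved by corestriction from a finite separable extension $K'/K$, since $R_{K'/K}R_{E/K'}=R_{E/K}$.

\begin{lemma}\label{lem:boundary}
Let $1\to B\to S\xrightarrow{\pi} P\to1$ be an exact sequence of $K$-groups of multiplicative type, with $B$ finite and $P=R_{E/K}\Gm$. Then the image of the boundary map $P(K)\to H^1(K,B)$ consists of toric classes.
\end{lemma}

\begin{proof}
Let $m$ be the exponent of $B$. The $m$-th power map of $S$ factors as $\lambda\circ\pi$ with $\lambda:P\to S$, and $\pi\circ\lambda$ is the $m$-th power map of $P$. Thus $\lambda$ defines a morphism from the Kummer sequence $1\to R_{E/K}\mu_m\to P\to P\to1$ to the given sequence, which is the identity on the last term. Compare the two boundary maps.
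\end{proof}

We use two known facts about flasque tori.

\smallskip
\noindent
(F1) If $B^\vee$ is split by a finite Galois extension $L/K$, there is an exact sequence as in lemma \ref{lem:boundary} in which $S$ is a flasque torus split by $L$ \cite[lemma 0.6 and proposition 1.3]{CTS87}.

\smallskip
\noindent
(F2) A flasque torus $S$ split by a cyclic extension is a direct factor of a quasi-trivial torus, and so $H^1(K,S)=0$ (\cite{EM}; see also \cite{CTS77}).

\begin{lemma}\label{lem:toric}
Let $B$ be a finite $\Gabs_K$-module.

\noindent
{\rm (a)} If $B$ is an $\ell$-group and the image of $\Gabs_K$ in $\Aut(B^\vee)$ has cyclic Sylow $\ell$-subgroups, every class in $H^1(K,B)$ is toric.

\noindent
{\rm (b)} If $B$ is cyclic of order not divisible by $8$, every class in $H^1(K,B)$ is toric.

\noindent
{\rm (c)} If $B$ is a cyclic $2$-group, every class in $2H^1(K,B)$ is toric.
\end{lemma}

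\begin{proof}
(a) Over some extension $K'/K$ of degree prime to $\ell$, the module $B^\vee$ is split by a cyclic extension. By (F1), (F2) and lemma \ref{lem:boundary}, all classes in $H^1(K',B)$ are toric. The corestriction from $K'$ to $K$ is onto.

(b) Apply (a) to each $B_\ell$, whose automorphism group is cyclic.

(c) Over some extension $K'/K$ of degree at most $2$, the Galois group acts on $B^\vee$ by integers congruent to $1$ modulo $4$, hence through a cyclic group. Apply (a) over $K'$ to the restriction of a given class, and corestrict.
\end{proof}

\section{The deformation lemma}\label{sec:def}

\subsection{The commutator class}
Let $A$ be an abelian normal subgroup of $G$, let $y\in G$ be central modulo $A$, and let $\Phi:\Gabs_F\to G$ be a homomorphism. Set
$$\varepsilon(g)=\Phi(g)\,y\,\Phi(g)^{-1}y^{-1}\in A\qquad(g\in\Gabs_F).$$
In computations inside $A$ we use additive notation. We write $ga$ and $ya$ for the conjugates of $a\in A$ by $\Phi(g)$ and by $y$. These two actions commute, because $\varepsilon(g)$ lies in $A$. We have $\varepsilon(gh)=\varepsilon(g)+g\,\varepsilon(h)$, so $\varepsilon$ defines a class
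$$e(\Phi,y)\in H^1(F,A_\Phi),$$
which we call the \emph{commutator class}. For $\varphi:\Gabs_k\to G$, the class $e(\varphi,y)\in H^1(k,A_\varphi)$ is defined in the same way.

\subsection{Statement of the lemma}
Let $n$ be the product of the order of $y$ and the exponent of $A$.

\begin{deflemma}\label{lem:def}
Assume that $e(\Phi,y)$ is toric. Then there exist homomorphisms $\chi:\Gabs_F\to\Zz/n$ and $\Phi':\Gabs_F\to G$ such that

\noindent
{\rm (i)} $\Phi'(g)\equiv y^{\chi(g)}\Phi(g)$ modulo $A$, for all $g\in\Gabs_F$,

\noindent
{\rm (ii)} the restrictions of $\Phi'$ and $\Phi$ to $\Gabs_{F_0}$ are conjugate,

\noindent
{\rm (iii)} $\chi$ maps $\ker(\Phi)\cap\Gabs_{k^\sep(T)}$ onto $\Zz/n$.
\end{deflemma}

\begin{remark}
Only the action of $\Gabs_F$ on $A$ enters the hypothesis. The morphism $\lambda$ that exhibits $e(\Phi,y)$ as a toric class need not be compatible in any way with the action of $y$.
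\end{remark}

\subsection{Proof of the deformation lemma \ref{lem:def}}
Write $e(\Phi,y)$ as the image of $c\in E^\times$ by $\lambda:R_{E/F}\mu_m\to A_\Phi$.

\subsubsection{Choice of the character}
Let $N/F$ be a finite Galois extension that contains the fixed field of $\ker(\Phi)$, splits $E$, and is such that $c$ is an $n$-th power in $E\otimes_FN$. Apply lemma \ref{lem:supply} to the trivial module $\Zz/n$. We obtain a character $\chi=\cor_{N/F}(\psi)$ that is trivial on $\Gabs_{F_0}$ and maps $\Gabs_{Nk^\sep}$ onto $\Zz/n$. In particular (iii) holds.

Let $F'/F$ be the cyclic extension of degree $n$ defined by $\chi$, let $\tau$ generate its Galois group, and set $E'=E\otimes_FF'$. Denote by $(c)$ the class of $c$ in $H^1(E,\mu_n)$. The projection formula gives
$$\chi_E\cup(c)=\cor_{E\otimes N/E}\bigl(\psi_{E\otimes N}\cup(c)_{E\otimes N}\bigr)=0$$
in $\Br(E)$. The left-hand side is the class of the cyclic algebra attached to $E'/E$ and $c$. Hence $c=N_{E'/E}(z)$ for some $z\in E'^\times$.

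\subsubsection{Adjustment above $T=0$}
As $\chi$ is trivial on $\Gabs_{F_0}$, the algebra $E'\otimes_FF_0$ is a product of copies of $E\otimes_FF_0$, indexed by $\Zz/n$ and permuted cyclically by $\tau$. Let $z_0$ be the element with component $c$ at the index $0$ and $1$ at all other indices. Then $z_0/z$ has norm $1$, so $z_0/z=\tau(t_0)/t_0$ for some unit $t_0$ of $E'\otimes_FF_0$. The $m$-th powers are open in the unit group of this algebra. By weak approximation there is $t\in E'^\times$ such that $t/t_0$ is an $m$-th power. Replace $z$ by $z\,\tau(t)/t$. The norm of $z$ is still $c$, and now $z/z_0$ is an $m$-th power in $E'\otimes_FF_0$.

Let $M$ be the module of families $x=(x_i)_{i\in\Zz/n}$ of elements of $A$, with the action
$$(g x)_{i+\chi(g)}=g\,x_i\qquad(g\in\Gabs_F).$$
The module $R_{E'/F}\mu_m$ is built from $R_{E/F}\mu_m$ in the same way, and the norm from $E'$ to $E$ corresponds to the sum of the components. Applying $\lambda$ to each component, we obtain from $z$ a class in $H^1(F,M)$. The sum map $M\to A_\Phi$ sends this class to $e(\Phi,y)$. As the sum map is onto, the class is represented by a cocycle $w=(w_i)$ such that
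\begin{equation}\label{eq:sum}
\sum_{i\in\Zz/n}w_i(g)=\varepsilon(g)\qquad(g\in\Gabs_F).
\end{equation}
Over $F_0$, the module $M$ is a direct sum of $n$ copies of $A_\Phi$, and our choice of $z$ shows that
\begin{equation}\label{eq:local}
\text{for $i\neq0$, the restriction of $w_i$ to $\Gabs_{F_0}$ is a coboundary.}
\end{equation}

\subsubsection{The lift}
For an integer $i\ge0$, let $[i]$ be the endomorphism $1+y+\dots+y^{i-1}$ of $A$, with $[0]=0$. It commutes with the action of $\Gabs_F$, and
$$[i+j]=[j]+y^j[i].$$
By the choice of $n$ we have $y^n=1$ and $[n]=0$, so $[i]$ only depends on $i$ modulo $n$. Raising $\Phi(g)\,y\,\Phi(g)^{-1}=\varepsilon(g)\cdot y$ to the $i$-th power gives, in $G$,
$$\Phi(g)\,y^i\,\Phi(g)^{-1}=\bigl([i]\varepsilon(g)\bigr)\cdot y^i.$$
It follows that, for a map $u:\Gabs_F\to A$, the formula
$$\Phi'(g)=u(g)\cdot y^{\chi(g)}\cdot\Phi(g)$$
defines a homomorphism if and only if, for all $g,h\in\Gabs_F$,
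\begin{equation}\label{eq:lift}
u(gh)=u(g)+y^{\chi(g)}g\,u(h)+y^{\chi(g)}[\chi(h)]\,\varepsilon(g).
\end{equation}
We solve this equation by $u=s-v$, where
$$s(g)=[\chi(g)]\,\varepsilon(g),\qquad v(g)=\sum_{i\in\Zz/n}[i]\,w_i(g).$$
Indeed, on the one hand,
\begin{align*}
s(gh)&=\bigl([\chi(g)]+y^{\chi(g)}[\chi(h)]\bigr)\bigl(\varepsilon(g)+g\,\varepsilon(h)\bigr)\\
&=s(g)+y^{\chi(g)}g\,s(h)+y^{\chi(g)}[\chi(h)]\,\varepsilon(g)+[\chi(g)]\,g\,\varepsilon(h).
\end{align*}
On the other hand, the cocycle relation for $w$ and \eqref{eq:sum} give
\begin{align*}
v(gh)&=v(g)+\sum_{i}[i+\chi(g)]\,g\,w_i(h)\\
&=v(g)+y^{\chi(g)}g\,v(h)+[\chi(g)]\,g\,\varepsilon(h).
\end{align*}
The difference of these two identities is \eqref{eq:lift}. So $\Phi'$ is a homomorphism, and it satisfies (i).

On $\Gabs_{F_0}$ we have $\chi=0$, hence $u=-\sum_{i\ne0}[i]\,w_i$. This is a coboundary by \eqref{eq:local}, which proves (ii). \qed

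\subsection{Reaching the whole group}

\begin{corollary}\label{cor:criterion}
Let $A$ be an abelian normal subgroup of $G$ such that $G/A$ is abelian, and let $y_1,\dots,y_r\in G$ generate $G$ modulo $A$. Let $\varphi:\Gabs_k\to G$ be a homomorphism. Assume that $e(\varphi,y_1)$ is toric and that, for $2\le i\le r$, the class $e(\Phi,y_i)$ is toric for every deformation $\Phi$ of $\varphi$. Then $\varphi$ has a deformation of geometric group $G$.
\end{corollary}

\begin{proof}
Let $\Phi_0$ be the constant deformation. The class $e(\Phi_0,y_1)$ is obtained from $e(\varphi,y_1)$ by extension of the base field, so it is toric. For $i=1,\dots,r$, let $\Phi_i$ be given by lemma \ref{lem:def} applied to $\Phi_{i-1}$ and $y_i$. By (ii), it is a deformation of $\varphi$.

Let $\Gamma_i$ be the image in $G/A$ of the geometric group of $\Phi_i$. By (i) and (iii), $\Gamma_i$ contains the class of $y_i$. By (i), it has the same image as $\Gamma_{i-1}$ modulo this class. Hence $\Gamma_i$ contains $\Gamma_{i-1}$ too, and $\Gamma_r=G/A$.

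Now apply lemma \ref{lem:supply} to $A_{\Phi_r}$, with $N$ the fixed field of $\ker(\Phi_r)$. Twist $\Phi_r$ by a cocycle in the resulting class, as in \S\ref{ssec:deformations}. We obtain a deformation of $\varphi$ that agrees with $\Phi_r$ modulo $A$ and maps $\Gabs_{Nk^\sep}$ onto $A$. Its geometric group is $G$.
\end{proof}

\section{Applications}

\subsection{Arbitrary fields}
The centralizer of a subgroup $H\subset G$ is denoted by $C_G(H)$.

\begin{theorem}\label{thm:anyfield}
Let $G$ be a finite group, $A$ an abelian normal subgroup such that $G/A$ is abelian, and $k$ a field of characteristic not dividing $|G|$. Then $\mathrm{BB}(G,k)$ holds in each of the following cases:

\noindent
{\rm (a)} $A$ is cyclic of order not divisible by $8$;

\noindent
{\rm (b)} $A$ is cyclic and has a complement in $G$;

\noindent
{\rm (c)} for each prime $\ell$ dividing $|A|$, with $m_\ell$ the exponent of $A_\ell$, the Sylow $\ell$-subgroup of $G/C_G(A_\ell)\times\Gal(k(\mu_{m_\ell})/k)$ is cyclic.
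\end{theorem}

Case (b) contains all semidirect products $\Zz/m\rtimes\Zz/n$; it removes, for these groups, the coprimality assumption of \cite{Bla99b}. Case (c) applies when $G/A$ is cyclic and the exponent $m$ of $A$ either is squarefree or satisfies $\mu_m\subset k$.

\begin{proof}
We check the hypotheses of corollary \ref{cor:criterion}. In case (a), all classes with values in $A$ are toric, over $k$ or over $F$, by lemma \ref{lem:toric} (b). In case (c), the Galois group acts on $A_\ell^\vee$ through a subquotient of the product in the statement, so all classes are toric by lemma \ref{lem:toric} (a).

In case (b), let $\Gamma$ be a complement and choose the generators $y_i$ in $\Gamma$. Write $\Phi(g)=a(g)\gamma(g)$ with $a(g)\in A$ and $\gamma(g)\in\Gamma$. Then $a$ is a cocycle with values in $A_\Phi$. As $\Gamma$ is abelian, the commutator cocycle of $y\in\Gamma$ is $\varepsilon=(1-y)a$. The element $y$ acts on $A_2$ as an odd integer, so the $2$-primary part of $e(\Phi,y)$ is twice a class, and it is toric by lemma \ref{lem:toric} (c). The odd part is toric by lemma \ref{lem:toric} (b). The same argument applies to $e(\varphi,y)$.
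\end{proof}

\begin{corollary}
Let $\ell$ be a prime and $k$ a field of characteristic different from $\ell$. Then $\mathrm{BB}(G,k)$ holds for every group $G$ of order dividing $\ell^4$.
\end{corollary}

\begin{proof}
The commutator subgroup $A$ of $G$ has order at most $\ell^2$, so it is abelian. If it is cyclic, use case (a). Otherwise $A\simeq(\Zz/\ell)^2$. Then $G/C_G(A)$ is an $\ell$-subgroup of $\mathrm{GL}_2(\mathbb F_\ell)$, hence is cyclic, and $[k(\mu_\ell):k]$ is prime to $\ell$. Use case (c).
\end{proof}

\subsection{Global fields}
For a non-split metacyclic group, the $2$-part of the commutator cocycle still takes its values in $2A_2$, but its class need not be twice a class. Over a global field the first property is enough.

\begin{lemma}\label{lem:global}
Let $k$ be a global field of characteristic different from $2$ and $B$ a $\Gabs_k$-module that is cyclic of order $2^j$. Every class in the image of $H^1(k,2B)\to H^1(k,B)$ is toric.
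\end{lemma}

\begin{proof}
Let $\rho:\Gabs_k\to(\Zz/2^j)^\times$ give the action on $B^\vee$. By lemma \ref{lem:toric} (a) we may assume that the image of $\rho$ is not cyclic. Then $j\ge3$ and the image contains all three involutions of $(\Zz/2^j)^\times$. So it equals $\{\pm1\}\times\Delta$, where $\Delta$ is cyclic of order $2^\nu\ge2$, generated by the class $\delta$ of an integer $q\equiv1$ modulo $4$. The $2$-adic valuation of $q-1$ is $j-\nu$, and that of $q^{2^\nu}-1$ is $j$.

Let $k'/k$ be the quadratic extension fixed by $\Delta$, and $L/k$ the cyclic extension of group $\Delta$ fixed by $\{\pm1\}$. Let $L_0$ be the subfield of index $2$ in $L$ that contains $k$.

\smallskip
\noindent
\emph{Step 1: embedding $B$ in a torus.} Let $U$ be the norm one torus of $k'/k$ and $V=R_{L/k}(U_L)$. The character group of $V$ is $\Zz[\Delta]$, on which an element $g\in\Gabs_k$ with $\rho(g)=\pm\delta^i$ acts as multiplication by $\pm\delta^i$. Multiplication by $\delta$ defines a $k$-automorphism of $V$, also denoted by $\delta$. The kernel $B^+$ of the isogeny $\delta-q:V\to V$ has character group
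$$\Zz[\Delta]/(\delta-q)\simeq\Zz/(q^{2^\nu}-1),$$
whose $2$-primary part is isomorphic to $B^\vee$. We identify $B$ with the $2$-primary part of $B^+$. Thus $\delta$ acts on $B$ as multiplication by $q$.

We have $H^1(k,U)=\Br(k'/k)$ and
$$H^1(k,V)=H^1(L,U)=\Br(Lk'/L).$$
These groups are killed by $2$. The automorphism $\delta$ acts on the second one as a generator of $\Gal(L/k)$, and the diagonal embedding $U\to V$ induces the restriction of Brauer classes. Let
$$\iota:H^1(k,B)\to H^1(k,V)$$
be the natural map.

\smallskip
\noindent
\emph{Step 2: a class $x$ is toric if $\iota(x)$ is restricted from $\Br(k'/k)$.} Suppose first that $\iota(x)=0$. Then $x$, viewed in $H^1(k,B^+)$, is the boundary of a point of $V(k)=U(L)$ for the isogeny $\delta-q$. By Hilbert's theorem 90, this point lifts to a $k$-point of $P=R_{Lk'/k}\Gm$ along the morphism $P\to V$, $c\mapsto c/\overline c$. Pull the isogeny back to $P$ and apply lemma \ref{lem:boundary}: the class $x$ is toric in $H^1(k,B^+)$. Projecting $B^+$ onto $B$ shows that it is toric in $H^1(k,B)$.

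Next, the subgroup of order $2$ of $B$ is fixed by $\delta$, so it is the subgroup $U[2]\simeq\mu_2$ of the diagonal torus. All classes in $H^1(k,\mu_2)$ are toric, and $H^1(k,U[2])\to H^1(k,U)$ is onto, since the target is killed by $2$. So if $\iota(x)$ is restricted from $\Br(k'/k)$, there is a toric class $x'$ with $\iota(x-x')=0$. By the first case, $x$ is toric.

\smallskip
\noindent
\emph{Step 3: local invariants.} Let $x$ come from $H^1(k,2B)$, and set $\xi=\iota(x)\in\Br(L)$. We have $\delta\xi=q\xi=\xi$, so $\xi$ is invariant under $\Gal(L/k)$. The involution $\delta^{2^{\nu-1}}$ acts on $B$ as multiplication by $1+2^{j-1}$, hence trivially on $2B$. So $2B$ lies in its fixed torus $R_{L_0/k}(U_{L_0})\subset V$. Therefore $\xi$ is the restriction of a class of order at most $2$ in $\Br(L_0)$.

Let $v$ be a place of $k$ that is not totally split in $L$. Its decomposition group is a non-trivial subgroup of the cyclic $2$-group $\Delta$, so it contains $\Gal(L/L_0)$. Hence $L/L_0$ has local degree $2$ at all places above $v$, and the invariants of $\xi$ vanish at these places.

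If $v$ is totally split in $L$, the Galois invariance of $\xi$ shows that it has the same invariant at all places above $v$. Let $\Sigma$ be the finite set of those $v$ for which this invariant is $1/2$. As $Lk'$ splits $\xi$, no place in $\Sigma$ splits in $k'$.

By the Chebotarev density theorem there is a finite place $v_0$, unramified in $Lk'$, with Frobenius $-\delta$. It is inert in $k'$ and in $L$; in particular $v_0\notin\Sigma$. By the reciprocity law there is $\beta\in\Br(k)$ with invariant $1/2$ at the places of $\Sigma$, with invariant $|\Sigma|/2$ at $v_0$, and with invariant $0$ elsewhere. The field $k'$ splits $\beta$. The restriction of $\beta$ to $L$ has the same invariants as $\xi$, since the local degree of $L/k$ at $v_0$ is even. So $\xi$ is restricted from $\Br(k'/k)$, and step 2 shows that $x$ is toric.
\end{proof}

\begin{proof}[Proof of theorem \ref{thm:main}]
Let $A$ be a cyclic normal subgroup of $G$ with $G/A$ cyclic, let $y$ generate $G$ modulo $A$, and let $\varphi:\Gabs_k\to G$ be a homomorphism. By corollary \ref{cor:criterion} with $r=1$, it suffices to show that $e(\varphi,y)$ is toric.

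The odd part of this class is toric by lemma \ref{lem:toric} (b). For $g\in\Gabs_k$, write $\varphi(g)=a\cdot y^i$ with $a\in A$. Then $\varepsilon(g)=(1-y)a$. As $y$ acts on $A_2$ as an odd integer, the $2$-primary part of $\varepsilon$ is a cocycle with values in $2A_2$. Its class is toric by lemma \ref{lem:global}.
\end{proof}

\end{document}
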